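\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.2in,right=1.2in,top=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\title[Immersed ancient solutions to $\alpha$-CSF]{Classification of immersed ancient flows by powers of curvature in $\mathbb{R}^2$}
\author{Claude}
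\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify closed locally convex ancient $\alpha$-curve shortening flows of every turning number $m$, for all $0<\alpha\leq 1$. If $\alpha\leq\frac13$, every such flow converges exponentially fast to a shrinker after rescaling, and the flows with a given limit form a family whose dimension we compute. This removes the embeddedness assumption from the theorem of Choi and Sun. If $\frac13<\alpha\leq1$, the flows that do not emanate from shrinkers have exactly $4m$ vertices at early times. They are determined by the curvatures at these vertices, and the closing condition is the only constraint on an alternating sequence of curvatures. For $\alpha>1$ we classify the Type I flows.
\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{0.5em}

\section{Introduction}

A smooth family of closed immersed curves $\Gamma_t\subset\R^2$ with curvature $\kappa>0$ is a \emph{closed locally convex $\alpha$-curve shortening flow} ($\alpha$-CSF) if
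\begin{equation}\label{eq:flow}
\partial_t\mathbf X=\kappa^\alpha\mathbf N,
\end{equation}
where $\mathbf X$ is the position and $\mathbf N$ is the unit normal in the direction of the curvature vector. The flow is \emph{ancient} if it is defined for all sufficiently negative $t$. Its turning number $m\geq1$ is constant in time, and the curves are embedded exactly when $m=1$.

Ancient flows have mostly been studied for $m=1$. Daskalopoulos--Hamilton--\v Se\v sum \cite{DHS} proved that circles and Angenent ovals are the only ones for $\alpha=1$, and Bourni--Clutterbuck--Nguyen--Stancu--Wei--Wheeler \cite{BCNSWW} obtained the analogue for $\frac23<\alpha<1$. At the affine-critical power $\alpha=\frac13$ there are only ellipses, by Chen \cite{Chen} and Ivaki \cite{Ivaki}. Below this power one has the following result.

\begin{theorem}[Choi--Sun \cite{CS}]\label{thm:CS}
Let $\alpha<\frac13$. After rescaling, a closed convex embedded ancient $\alpha$-CSF converges exponentially fast to a shrinker as $t\to-\infty$. It belongs to the family constructed in \cite{CS0}, whose dimension is the Morse index of the shrinker.
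\end{theorem}

Choi and Sun also showed that smooth embedded flows of finite entropy are circles if $\alpha>\frac13$. In both cases compactness comes from the entropy of the enclosed convex body, so the proofs use embeddedness.

For $m\geq2$ there are many more examples. The immersed shrinkers were classified by Abresch--Langer \cite{AL} and Epstein--Weinstein \cite{EW} for $\alpha=1$, and by Andrews \cite{A03} for all $\alpha$. For $\alpha=1$, Angenent--You \cite{AY} built locally convex ancient flows from chains of Grim Reapers. See Choi--Seo--Su--Zhao \cite{CSSZ} for the classification of embedded, possibly non-convex, flows of finite entropy with $\alpha=1$.

The goal of this paper is to classify the ancient flows for every $m$ and every $\alpha\leq1$. Throughout,
\[
q=1/\alpha,\qquad \omega=\sqrt{1+q},\qquad \T=\R/2\pi m\Z .
\]
We parametrize the curves by the angle $\theta\in\T$ with $\mathbf N=-(\cos\theta,\sin\theta)$, and primes denote $\theta$-derivatives. The support function $u=-\langle\mathbf X,\mathbf N\rangle$ and the speed $v=\kappa^\alpha$ satisfy $u''+u=v^{-q}$, $u_t=-v$, and
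\begin{equation}\label{eq:v}
v_t=\alpha v^{1+q}(v''+v).
\end{equation}
By a solution of \eqref{eq:v} we mean a smooth positive solution on $\T$. It is the speed of a closed flow, unique up to translation, if and only if
\begin{equation}\label{eq:closing}
\int_\T v^{-q}e^{i\theta}d\theta=0.
\end{equation}
This integral does not depend on $t$. We rescale by
\[
\lambda=\big((1+\alpha)|t|\big)^{\frac1{1+\alpha}},\qquad \tau=-\log\lambda,\qquad \bar u=\lambda^{-1}u,\qquad \bar v=\lambda^\alpha v\qquad (t<0).
\]
A \emph{shrinker} is a positive solution on $\T$ of $h''+h=h^{-q}$. By \cite{A03}, for $\alpha\neq\frac13$ the shrinkers are, up to rotation, $h\equiv1$ and one solution with $k$ maxima for each integer $k$ such that $k/m$ lies strictly between $\omega$ and $\min\{2,1+q\}$. For $\alpha=\frac13$ they are the $m$-fold centered ellipses of area $\pi$. We define $d(h)$ by the following table.
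\[
\begin{array}{c|cc}
 & \alpha\leq\frac13 & \alpha>\frac13\\[2pt] \hline
h\equiv1 & 2\lceil m\omega\rceil-1 & 2\lfloor m\omega\rfloor+1\\
h\not\equiv 1\text{ with $k$ maxima} & 2k-1 & 2k
\end{array}
\]

\begin{definition}
A set of ancient flows converging to $h$ after rescaling is a \emph{$d$-parameter family} if there is a $C^1$-embedded open $d$-dimensional disc $\mathcal D\subset C^2(\T)$ through $h$ with two properties. Each point of $\mathcal D$ is the slice $\bar u(\cdot,0)$ of exactly one flow in the set, and each flow in the set has $\bar u(\cdot,\tau)\in\mathcal D$ for $\tau\ll0$.
\end{definition}

A shift of $\tau$ is a parabolic dilation, so $\mathcal D$ lists the whole family up to dilation. Translations of space-time are counted among the parameters.

\begin{theorem}\label{thm:main}
Let $0<\alpha\leq\frac13$ and $m\geq1$. For every closed locally convex ancient $\alpha$-CSF of turning number $m$, the function $\bar u(\cdot,\tau)$ converges smoothly and exponentially fast to a shrinker as $\tau\to-\infty$. For every shrinker $h$, the flows converging to $h$ form a $d(h)$-parameter family.
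\end{theorem}

Above the affine-critical power two kinds of flows occur. We distinguish them by curvature, rather than by the isoperimetric ratio as in \cite{CS}.

\begin{definition}
An ancient solution of \eqref{eq:v} is of \emph{Type I} if $|\log\bar v|$ stays bounded as $\tau\to-\infty$, and of \emph{Type II} otherwise.
\end{definition}

\begin{theorem}\label{thm:I}
Let $\alpha>\frac13$ and $m\geq1$. Every closed locally convex ancient $\alpha$-CSF of Type I converges smoothly to a shrinker after rescaling, and the flows converging to $h$ form a $d(h)$-parameter family. The convergence is exponential unless $h\equiv1$ and $m\omega\in\Z$. In that case it is exponential on a $(d(h)-2)$-parameter subfamily, and has the exact order $|\tau|^{-1/2}$ for all other flows.
\end{theorem}

The slow convergence does not occur for embedded curves. The first example is $m=2$, $\alpha=\frac45$.

A \emph{vertex} is a strict local extremum of the curvature, or equivalently of $v(\cdot,t)$. We consider the cone of alternating sequences
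\[
\cC=\{c\in(0,\infty)^{4m}:\ c_1>c_2<c_3>\cdots>c_{4m}<c_1\}.
\]

\begin{theorem}\label{thm:II}
Let $\frac13<\alpha\leq1$ and $m\geq1$.
\begin{enumerate}[\rm(i)]
\item An ancient solution of \eqref{eq:v} is of Type II if and only if it has exactly $4m$ vertices at all sufficiently negative times.
\item For every $c\in\cC$ there is exactly one solution $v_c$ of \eqref{eq:v} on $\T\times(-\infty,0]$ whose vertices at $t=0$ are $4m$ points $0=\theta_1<\dots<\theta_{4m}<2\pi m$ with $v_c(\theta_j,0)=c_j$. It depends continuously on $c$. Up to rotation and time translation, the Type II solutions are exactly the $v_c$.
\item The solutions $v_c(\cdot+\varphi,\cdot)$ that satisfy \eqref{eq:closing} form a non-empty topological manifold of dimension $4m-1$.
\end{enumerate}
\end{theorem}

Part (ii) is a parabolic analogue of Davis' theorem \cite{Davis} on polynomials with prescribed extreme values, and we use the covering space argument familiar from that setting.

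\bigskip
\noindent\textbf{Open problems}

The three theorems cover all closed locally convex ancient flows with $\alpha\leq1$. We do not classify the Type II flows with $\alpha>1$. There, limits of solutions can have flat sides, and our proofs of Proposition \ref{prop:shape} and Lemma \ref{lem:compact} do not apply. We also have no explicit formula for \eqref{eq:closing} in terms of $c$ when $m\geq2$.

\bigskip
\noindent\textbf{Outline of the paper}

By the Harnack inequality, the speed of an ancient flow is itself the support function of a weakly locally convex curve. In Section \ref{sec:limits} we bound the area of that curve. This bound replaces the entropy, and it quickly shows that all flows with $\alpha<\frac13$ are of Type I.

In Section \ref{sec:II} we show that a Type II solution has $2m$ equally spaced tips along a sequence of times. Comparing one solution with a rotation of another, we deduce that their difference changes sign at most $4m$ times. No rate of convergence is needed.

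In Section \ref{sec:classI} we prove Theorems \ref{thm:main} and \ref{thm:I}, and in Section \ref{sec:classII} we prove Theorem \ref{thm:II}. The appendix computes the Morse indices of the shrinkers.

\section{Tangent flows at infinity}\label{sec:limits}

\subsection{Preliminary}
Integrals are over $\T$ with respect to $d\theta$ unless indicated otherwise. The radius of curvature $r=v^{-q}$ satisfies $r_t=-(v''+v)$. Hence
\begin{equation}\label{eq:length}
\frac{d}{dt}\int r=-\int v,\qquad
\frac{d}{dt}\int_a^{a+\pi}r\sin(\theta-a)\,d\theta=-v(a)-v(a+\pi).
\end{equation}
We use standard parabolic theory freely. Bounds for $v$ and $1/v$ give bounds for all derivatives away from the initial time. The minimum of $v$ does not decrease, a solution continues as long as it is bounded, and it depends continuously on its initial data.

We recall the Harnack inequality of Chow \cite{Chow} and Andrews \cite{A94}. The function $P=v_t/v$ solves $P_t=\alpha v^{1+q}P''+2\alpha v^qv'P'+(1+q)P^2$. By the maximum principle, a solution that starts at time $-T$ satisfies
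\begin{equation}\label{eq:harnack}
\frac{v_t}{v}=\alpha v^q(v''+v)\geq-\frac1{(1+q)(t+T)}.
\end{equation}
In particular $v''+v\geq0$ for ancient solutions. For any smooth $g$,
\begin{equation}\label{eq:duhamel}
g(\theta)=g(x)\cos(\theta-x)+g'(x)\sin(\theta-x)+\int_x^\theta\sin(\theta-s)(g''+g)(s)\,ds .
\end{equation}
So $g''+g\geq0$ implies
\begin{equation}\label{eq:convex}
g(\theta)\geq g(x)\cos(\theta-x)+g'(x)\sin(\theta-x)\quad\text{for }|\theta-x|\leq\pi .
\end{equation}
Taking $\theta=x\pm\frac\pi2$ gives $|g'|\leq\max g$.

Let $z(g)$ be the number of sign changes of $g$ on $\T$. It is lower semicontinuous under pointwise convergence.

\begin{theorem}[Sturm; see \cite{Ang88,Matano}]\label{thm:sturm}
Let $w\not\equiv0$ be a smooth solution of $w_t=aw''+bw'+cw$ on $\T\times[t_1,t_2]$, with smooth coefficients and $a>0$. Then $z(w(\cdot,t))$ is non-increasing. For $t>t_1$ the number of zeros of $w(\cdot,t)$ is finite and non-increasing, and it drops strictly across every time at which there is a multiple zero.
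\end{theorem}

This applies to $v'$, to the difference of two speeds, and to the difference of two support functions. In particular, two solutions that agree at one time coincide.

Let $\cA$ be the set of solutions of \eqref{eq:v} on $\T\times(-\infty,0]$. Any ancient solution belongs to $\cA$ after a time translation. Such a translation changes $\tau$ by $O(e^{(1+\alpha)\tau})$ and $\lambda$ by a factor $1+O(e^{(1+\alpha)\tau})$. So it affects neither the type, nor the limit, nor exponential convergence. In this section and the next, $v\in\cA$, $\tau\leq0$, and constants may depend on $v$.

Put $f(x)=x-x^{-q}$. The rescaled functions satisfy
\begin{equation}\label{eq:rescaled}
\bar v_\tau=\alpha\bar v^{1+q}\big(\bar v''+f(\bar v)\big),\qquad
\bar u_\tau=\bar u-\bar v=\bar u-(\bar u''+\bar u)^{-\alpha}.
\end{equation}
A primitive of $f$ is $W(x)=\frac12x^2+\frac{1}{q-1}x^{1-q}$ if $q\neq1$, and $W(x)=\frac12x^2-\log x$ if $q=1$. The usual energy of the first equation is
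\begin{equation}\label{eq:F}
F(\tau)=\int\big( W(\bar v)-\tfrac12\bar v'^2\big),\qquad
\frac{dF}{d\tau}=D(\tau):=\alpha\int\bar v^{1+q}\big(\bar v''+f(\bar v)\big)^2 .
\end{equation}
Compare \cite{Ang91,LPT}, where this equation is studied forward in time for immersed curves.

\begin{lemma}\label{lem:loj}
Suppose that $F$ is bounded below, and that $|F-F_*|\leq CD$ for $\tau\ll0$ with a constant $F_*$. Then $\int_{-\infty}^\tau D^{1/2}\,d\tau\leq Ce^{\delta\tau}$ for some $\delta>0$.
\end{lemma}

\begin{proof}
$D$ is integrable and $F$ is monotone, so $F\to F_*$ as $\tau\to-\infty$. Thus $y=F-F_*$ satisfies $0\leq y\leq Cy_\tau$, and $y\leq Ce^{\tau/C}$. Now apply the Cauchy--Schwarz inequality on unit time intervals.
\end{proof}

\subsection{Integral estimates}

\begin{proposition}[area estimate]\label{prop:area}
Let $\alpha\leq1$. Then
\begin{equation}\label{eq:area}
\int\bar v(\bar v''+\bar v)\leq C,\qquad\text{and}\qquad\int\bar v^{1-q}\leq C.
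\end{equation}
Moreover, for every $\delta\in(0,1)$ there is $c(\delta)>0$ such that $\max_J\bar v(\cdot,\tau)\geq c(\delta)$ for every interval $J$ of length $\delta$.
\end{proposition}

\begin{proof}
If $q>1$, then
\[
\tfrac12\int\bar v(\bar v''+\bar v)+\tfrac1{q-1}\int\bar v^{1-q}=F(\tau)\leq F(0).
\]
Both terms are non-negative by the Harnack inequality, and all assertions follow.

Let $q=1$. As in Hamilton's entropy argument, $B=\int v(v''+v)=\int v_t/v>0$ satisfies $B_t=2\int(v_t/v)^2\geq B^2/(\pi m)$. Hence $B\leq\pi m/|t|$, which gives \eqref{eq:area}. Next, $U=\int_t^0v(\cdot,s)\,ds>0$ has $U''+U=r-r(\cdot,0)\geq0$ and
\[
-\frac d{dt}\int U(U''+U)=2\int v(U''+U)\leq2\int vr=4\pi m .
\]
Let $R=\min_J(U''+U)$. Testing with a non-negative bump function in $J$ gives $R\leq C_\delta\int_JU$. Therefore $R^2\leq C_\delta\int U(U''+U)\leq C_\delta|t|$. So $\min_Jr\leq C_\delta|t|^{1/2}$, which is the last assertion.
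\end{proof}

\begin{proposition}[curvature estimate]\label{prop:sub}
If $\alpha<\frac13$, every $v\in\cA$ is of Type I.
\end{proposition}

\begin{proof}
Let $g=\bar v(\cdot,\tau)$ and $M=\max g$. By \eqref{eq:convex} we have $\int g\geq2M$ and $|g'|\leq M$. Hence
\begin{equation}\label{eq:minmax}
C\geq\int g(g''+g)\geq\min g\int g\geq2M\min g .
\end{equation}
If $M\geq1$, it follows that $g\leq C/M$ on an interval of length $M^{-2}$, so $\int g^{1-q}\geq cM^{q-3}$. Since $q>3$, \eqref{eq:area} bounds $M$. Then $\int_0^1(\min g+Cs)^{1-q}ds\leq C$, which bounds $\min g$ from below.
\end{proof}

At the critical power we use Hill's equation instead.

\begin{lemma}\label{lem:affine}
If $\alpha=\frac13$, then $\bar v^{-2}$ converges exponentially fast in $L^1(\T)$ as $\tau\to-\infty$, and the limit has integral $2\pi m$.
\end{lemma}

\begin{proof}
Let $g=\bar v(\cdot,\tau)$, $ds=g^{-2}d\theta$, $\ell=\int ds\leq C$, and $Q=g^3(g''+g)$. Then
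\begin{equation}\label{eq:affine}
2F=2\ell+\int(Q-1)ds,\quad D=\tfrac13\int(Q-1)^2ds,\quad (\bar v^{-2})_\tau=-\tfrac23(Q-1)\bar v^{-2}.
\end{equation}
The solutions of $y_{ss}+Qy=0$ are $y=(a\cos\theta+b\sin\theta)/g$. Each non-zero one is periodic with $2m$ zeros. So every solution of the Pr\"ufer equation $\phi_s=1+(Q-1)\sin^2\phi$ increases by exactly $2\pi m$ over a period.

Take two solutions with $\phi_2-\phi_1=\frac\pi2$ initially. Over a period, $|\phi_2-\phi_1-\frac\pi2|\leq\int|Q-1|ds$, so $|\sin^2\phi_1+\sin^2\phi_2-1|$ has the same bound. Adding the two equations and integrating, we obtain
\[
|4\pi m-2F|\leq\Big(\int|Q-1|ds\Big)^2\leq3\ell D .
\]
Since $F\geq0$, Lemma \ref{lem:loj} applies. By \eqref{eq:affine}, $\|(\bar v^{-2})_\tau\|_{L^1}\leq CD^{1/2}$, which gives the convergence. Along a sequence with $D\to0$ we have $F\to2\pi m$ and $F-\ell\to0$.
\end{proof}

\subsection{Backward convergence}
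We need a monotone quantity that is bounded for all $\alpha\leq1$. We use a functional of Zelenyak's type \cite{Z}. For $\alpha=1$ it is Huisken's Gaussian length \cite{Huisken} of the curve with support function $\bar v$. Let
\[
\Lambda(p)=e^{-p^2/2}+p\int_0^pe^{-s^2/2}ds,\quad H(\tau)=\int e^{-W(\bar v)}\Lambda(\bar v'),\quad E=\tfrac12\bar v'^2+W(\bar v).
\]
Since $\Lambda_{pp}=\Lambda-p\Lambda_p=e^{-p^2/2}$, integration by parts gives
\begin{equation}\label{eq:H}
H_\tau=-\alpha\int e^{-E}\bar v^{1+q}\big(\bar v''+f(\bar v)\big)^2 .
\end{equation}

\begin{lemma}\label{lem:H}
If $\alpha\leq1$, then $0\leq H\leq C$.
\end{lemma}

\begin{proof}
Let $g=\bar v(\cdot,\tau)$. We have $0<\Lambda(p)\leq1+2|p|$, and $(1+x)e^{-W(x)}$ is bounded and integrable on $(0,\infty)$. So it suffices to bound $\int_{\{|g'|>g\}}e^{-W(g)}|g'|$. The inequality $g''+g\geq0$ says that $(\arctan(g'/g))'\geq-1$. Hence a component of $\{g'\neq0\}$ that meets $\{|g'|>g\}$ has length at least $\frac\pi4$. There are at most $8m$ such components, and each contributes at most $\int_0^\infty e^{-W}dx$.
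\end{proof}

Put $N(\tau)=\max|\log\bar v(\cdot,\tau)|$.

\begin{lemma}\label{lem:limit}
Suppose that $\alpha\leq1$ or that $v$ is of Type I. If $\tau_i\to-\infty$ and $N(\tau_i)\leq K$, then a subsequence of $\bar v(\cdot,\tau_i)$ converges uniformly to a shrinker.
\end{lemma}

\begin{proof}
As $|\bar v'|\leq\max\bar v$, a subsequence converges uniformly to some $g>0$. Comparison with solutions independent of $\theta$ gives $N\leq K+1$ on $[\tau_i,\tau_i+\sigma]$, with $\sigma=\sigma(K)>0$. So a further subsequence of $\bar v(\cdot,\tau_i+s)$ converges smoothly for $s\in(0,\sigma]$. Either $H$ or $F$ is bounded, so by \eqref{eq:H} or \eqref{eq:F} the limit is a stationary solution $h$. Finally, $\bar r=\bar v^{-q}$ solves $\bar r_\tau=\bar r-(\bar v''+\bar v)$. For smooth $\eta$, the integral $\int\bar r\eta$ is therefore uniformly Lipschitz on $[\tau_i,\tau_i+\sigma]$. Hence $g=h$.
\end{proof}

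\begin{corollary}\label{cor:dich}
If $\alpha\leq1$ and $v$ is of Type II, then $N(\tau)\to\infty$ as $\tau\to-\infty$.
\end{corollary}

\begin{proof}
Otherwise, for every large $K$ there are $\tau_i\to-\infty$ with $N(\tau_i)=K$. They give a limit shrinker with $\max|\log h|=K$. For $\alpha\neq\frac13$ this is impossible because there are finitely many shrinkers up to rotation. For $\alpha=\frac13$ it is impossible because the limit is unique by Lemma \ref{lem:affine}.
\end{proof}

\section{Type II asymptotic behavior}\label{sec:II}

In this section $\alpha\leq1$. We call a sequence $\tau_i\to-\infty$ \emph{good} for $v$ if $H_\tau(\tau_i)\to0$. By Lemma \ref{lem:H}, any two solutions have a common good sequence. Given $g_i=\bar v(\cdot,\tau_i)$, we call $b\in\R$ a \emph{valley} if there are points $x_i\to b$ with $g_i(x_i)\to0$.

\begin{proposition}[backward shape]\label{prop:shape}
Let $v\in\cA$ be of Type II and let $\tau_i$ be good. After passing to a subsequence, there is $a\in\R$ such that all points of $a+\pi\Z$ are valleys, and
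\[
g_i\to\infty,\qquad g_i'/g_i\to\cot(\theta-a)\qquad\text{locally uniformly on }\R\setminus(a+\pi\Z).
\]
\end{proposition}

\begin{proof}
Let $E_i=\frac12g_i'^2+W(g_i)$. We first show that
\begin{equation}\label{eq:Einfty}
\min E_i\to\infty .
\end{equation}
Suppose that $\min E_i\leq K$ along a subsequence. Since $q\geq1$, $W$ tends to $\infty$ at $0$ and at $\infty$. So $g_i$, $1/g_i$ and $g_i'$ are bounded on $\{E_i\leq K+1\}$. As $E_i'=g_i'(g_i''+f(g_i))$, \eqref{eq:H} gives
\[
\int_{\{E_i\leq K+1\}}|E_i'|\leq C|H_\tau(\tau_i)|^{1/2}\to0 .
\]
Hence $E_i\leq K+1$ everywhere for large $i$, contrary to Corollary \ref{cor:dich}.

The estimate \eqref{eq:minmax} holds for all $\alpha\leq1$, and it bounds $\min g_i$. So \eqref{eq:Einfty} at a minimum point forces $\min g_i\to0$, and along a subsequence there is a valley $a$. By periodicity it remains to prove the following claim: if $b$ is a valley, then $g_i\to\infty$ and $g_i'/g_i\to\cot(\theta-b)$ locally uniformly on $(b,b+\pi)$, and $b+\pi$ is a valley.

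Let $x_i\to b$ with $g_i(x_i)\to0$, and fix a small $\delta>0$. By Proposition \ref{prop:area} there is a first point $y_i\in(x_i,x_i+\delta]$ with $g_i(y_i)=c(\delta)$. There $g_i'\geq0$, so $g_i'(y_i)\to+\infty$ by \eqref{eq:Einfty}. By \eqref{eq:convex}, $g_i\to\infty$ uniformly on $[b+2\delta,b+\pi-\delta]$.

Let $S_i$ be the solution of $S''+S=0$ that agrees with $g_i$ to first order at $b+\frac\pi2$. Suppose that $g_i\geq\varepsilon$ on an interval $J\ni b+\frac\pi2$ of length less than $2\pi$. Then \eqref{eq:duhamel} and \eqref{eq:area} give
\begin{equation}\label{eq:sinusoid}
|g_i-S_i|+|g_i'-S_i'|\leq2\int_J(g_i''+g_i)\leq C/\varepsilon\quad\text{on }J .
\end{equation}
Hence $S_i\to+\infty$ at every point of $(b,b+\pi)$. The amplitude $M_i$ of $S_i$ therefore tends to $\infty$, and $S_i/M_i\to\sin(\theta-b)$. With \eqref{eq:sinusoid} this gives the limit of $g_i'/g_i$.

If $b+\pi$ were not a valley, there would be small $\varepsilon,\delta>0$ and a subsequence with $g_i\geq\varepsilon$ on $[b+\frac\pi2,b+\pi+\delta]$. Then \eqref{eq:sinusoid} would give $g_i(b+\pi+\delta)\to-\infty$, which is absurd.
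\end{proof}

\begin{corollary}\label{cor:typeI}
If $\alpha\leq\frac13$, every ancient solution of \eqref{eq:v} is of Type I.
\end{corollary}

\begin{proof}
For $\alpha<\frac13$ this is Proposition \ref{prop:sub}. For $\alpha=\frac13$, a Type II solution would have $g_i^{-2}\to0$ almost everywhere, contrary to Lemma \ref{lem:affine}.
\end{proof}

\begin{theorem}[intersection bound]\label{thm:zero}
If $v,\tilde v\in\cA$ are of Type II, then for all $\varphi\in\R$ and $t\leq0$
\[
z\big(v(\cdot+\varphi,t)-\tilde v(\cdot,t)\big)\leq4m .
\]
Moreover $z(v'(\cdot,t))\leq4m$, with equality for $t\ll0$.
\end{theorem}

\begin{proof}
Choose a common good sequence along which Proposition \ref{prop:shape} holds for both solutions. Let $g_i$ and $\tilde g_i$ be the rescaled slices of $v(\cdot+\varphi,\cdot)$ and $\tilde v$. For $\varphi$ outside a discrete set, their valleys $a+\pi\Z$ and $b+\pi\Z$ are disjoint, and we may assume $a<b<a+\pi$. Choose $x_i\to a$ and $y_i\to b$ with $g_i(x_i)\to0$ and $\tilde g_i(y_i)\to0$. Then $w_i=\log g_i-\log\tilde g_i$ is negative at $x_i$ and positive at $y_i$ for large $i$.

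We claim that $w_i'>0$ at every zero of $w_i$ in $[x_i,y_i]$, for large $i$. Otherwise, along a subsequence, there are zeros $s_i\to s\in[a,b]$ with $w_i'(s_i)\leq0$. If $a<s<b$, then
\[
w_i'(s_i)\to\cot(s-a)-\cot(s-b+\pi)>0,
\]
because $0<s-a<s-b+\pi<\pi$. If $s=a$, then $g_i(s_i)=\tilde g_i(s_i)\to\infty$ and $\tilde g_i'/\tilde g_i$ is bounded at $s_i$, while \eqref{eq:convex} gives
\[
\frac{g_i'(s_i)}{g_i(s_i)}\geq\frac{\cos(s_i-x_i)-g_i(x_i)/g_i(s_i)}{\sin(s_i-x_i)}\to+\infty .
\]
If $s=b$, then in the same way $g_i'/g_i$ is bounded and $\tilde g_i'/\tilde g_i\to-\infty$ at $s_i$. Each case is a contradiction.

So $w_i$ has exactly one zero in $[x_i,y_i]$. The same argument applies between any two consecutive valleys, with the roles of the solutions exchanged where necessary. Hence $w_i$ has exactly $4m$ zeros on $\T$. Since $\tau_i\to-\infty$, Theorem \ref{thm:sturm} gives the bound for all $t\leq0$. Lower semicontinuity extends it to all $\varphi$.

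Taking $\tilde v=v$, dividing by $\varphi$ and letting $\varphi\to0$, we get $z(v')\leq4m$. Proposition \ref{prop:shape} gives $z(g_i')\geq4m$ for large $i$, and this persists at all earlier times.
\end{proof}

\section{Classification of Type I flows}\label{sec:classI}

In this section $\alpha>0$ is arbitrary. Both equations in \eqref{eq:rescaled} have the form
\begin{equation}\label{eq:general}
g_\tau=a(g,g'')\big(g''+f(g)\big),
\end{equation}
where $a$ is smooth and positive, and $a=\alpha h^{1+q}$ at a shrinker $h$. For $\bar u$, this follows by writing $\bar u=(\bar u^{-q})^{-\alpha}$. So both have the linearization
\[
\cL=\alpha h^{1+q}(\partial_\theta^2+1)+1 ,
\]
which is self-adjoint in $L^2(h^{-1-q}d\theta)$. The Morse index $I(h)$ is the number of its positive eigenvalues. We call $h$ \emph{resonant} if $h\equiv1$, $m\omega\in\Z$ and $\alpha\neq\frac13$. By Proposition \ref{prop:index}, $I(h)=d(h)$, except that $I(h)=d(h)-2$ when $h$ is resonant and $\alpha>\frac13$.

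\subsection{Uniqueness of the limit}

\begin{proposition}[fast convergence]\label{prop:conv}
If $v\in\cA$ is of Type I, then $\bar v$ converges smoothly to a shrinker $h$ as $\tau\to-\infty$. The convergence is exponential if $h$ is not resonant. If the flow is closed, the same holds for $\bar u$.
\end{proposition}

\begin{proof}
All derivatives of $\bar v$ are bounded for $\tau\leq0$. By interpolation it suffices to prove convergence in $L^1$. For $\alpha=\frac13$ we use Lemmas \ref{lem:affine} and \ref{lem:limit}.

Let $\alpha\neq\frac13$. The backward limit set is connected, so by Lemma \ref{lem:limit} it consists of rotations of one shrinker $h$. If $h$ is resonant, this set is a point and we are done. Otherwise $\ker\cL=\R h'$ by Proposition \ref{prop:index}. Let $h_\varphi$ be a rotation of $h$ closest to $\bar v(\cdot,\tau)$ in $L^2$. For $\tau\ll0$, the function $w=\bar v-h_\varphi$ is small in $C^2$ and orthogonal to $h_\varphi'$. Therefore
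\[
\|w\|_{H^2}\leq C\|w''+(1+qh_\varphi^{-1-q})w\|_{L^2}\leq CD^{1/2}+C\|w\|_{L^\infty}\|w\|_{L^2}.
\]
The last term can be absorbed. Since $h_\varphi$ is a critical point of the energy, with a value $F_*$ independent of $\varphi$, we get $|F-F_*|\leq C\|w\|_{H^1}^2\leq CD$. Now Lemma \ref{lem:loj} and $\|\bar v_\tau\|_{L^2}\leq CD^{1/2}$ give exponential convergence to a fixed rotation of $h$.

With $h$ denoting the limit, the statement for $\bar u$ follows from
\[
\bar u(\cdot,\tau)-h=e^\tau\big(\bar u(\cdot,0)-h\big)+\int_\tau^0e^{\tau-s}\big(\bar v(\cdot,s)-h\big)ds .\qedhere
\]
\end{proof}

\subsection{Flows with a given limit}
Where \cite{CS} compares solutions mode by mode, we use the center-unstable manifold theorem for fully nonlinear parabolic equations. Let $X=C^{4m,1/2}(\T)$, and let $Y$ be the sum of the eigenspaces of $\cL$ with non-negative eigenvalues.

\begin{theorem}[{\cite{DL}, \cite[Section 9.2]{Lunardi}}]\label{thm:cu}
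For either equation \eqref{eq:general}, there are a neighborhood $\mathcal U\subset X$ of $h$ and a locally invariant $C^5$ manifold $\cW\subset X$ through $h$ with $T_h\cW=Y$ such that the following hold. On $\cW$ the equation reduces to a $C^4$ ordinary differential equation with linear part $\cL|_Y$. Every solution that stays in $\mathcal U$ for $\tau\leq\tau_0$ lies in $\cW$ for $\tau\leq\tau_0$.
\end{theorem}

For the reduced equation we use three classical facts; see \cite{Carr,V}.
\begin{enumerate}[(a)]
\item The solutions that converge to $h$ exponentially as $\tau\to-\infty$ are those that eventually lie on the local unstable manifold, which has dimension $I(h)$.
\item A solution that converges to $h$ as $\tau\to-\infty$ differs by an exponentially small term from a solution on a center manifold.
\item If $h$ is asymptotically stable for backward time within the center manifold, then it is so within $\cW$.
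\end{enumerate}

The next coefficient was computed for $m=1$ in \cite[Section 4]{CS}. Its sign changes at $\alpha=\frac13$.

\begin{lemma}[neutral modes]\label{lem:normal}
Let $h$ be resonant. Write a solution on the center manifold as $g=1+\xi+\Psi(\xi)$, with $\xi\in\ker\cL$ and $\Psi\perp\ker\cL$. The amplitude $A$ of $\xi$ satisfies
\[
A_\tau=\tfrac1{12}(q+1)(3-q)A^3+O(A^4).
\]
\end{lemma}

\begin{proof}
We have $\xi=A\cos\psi$ with $\psi=\omega\theta-\varphi(\tau)$, and $\Psi=O(A^2)$, $d\Psi=O(A)$. Also
\[
f(1+x)=\omega^2x+f_2x^2+f_3x^3+O(x^4),\quad f_2=-\tfrac{q(q+1)}2,\quad f_3=\tfrac{q(q+1)(q+2)}6 .
\]
Since $1/a=q+O(A)$, equation \eqref{eq:general} becomes
\[
\Psi''+\omega^2\Psi+f_2(\xi^2+2\xi\Psi)+f_3\xi^3=q\,\xi_\tau+O(A^4+A\|\xi_\tau\|).
\]
As $\xi^2\perp\ker\cL$, projection to $\ker\cL$ gives $\xi_\tau=O(A^3)$. The quadratic terms then give
\[
\Psi=\frac{f_2A^2}{\omega^2}\Big(-\frac12+\frac16\cos2\psi\Big)+O(A^3).
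\]
Projecting once more, we obtain
\[
q\,\xi_\tau=\Big(\frac{3f_3}4-\frac{5f_2^2}{6\omega^2}\Big)A^2\xi+O(A^4)=\frac{q(q+1)(3-q)}{12}A^2\xi+O(A^4).\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm:main} and \ref{thm:I}}]
By Corollary \ref{cor:typeI} and Proposition \ref{prop:conv}, $\bar u$ converges to a shrinker $h$. By Theorem \ref{thm:cu} it lies in $\cW$ for $\tau\ll0$. Conversely, a solution in $\cW$ near $h$ is smooth and has $\bar u''+\bar u>0$, so it is a rescaled closed locally convex flow. A flow is determined by one slice, by Theorem \ref{thm:sturm}.

If $h$ is not resonant, the convergence is exponential. By (a), we can take for $\mathcal D$ a small disc in the unstable manifold.

Let $h$ be resonant and $\alpha<\frac13$. By Lemma \ref{lem:normal}, a small positive $A$ decreases in $\tau$, so it cannot tend to $0$ as $\tau\to-\infty$. By (b) the convergence is again exponential, and we conclude in the same way.

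Let $h$ be resonant and $\alpha>\frac13$. Now every small positive $A$ tends to $0$ as $\tau\to-\infty$, and $(A^{-2})_\tau$ tends to a negative constant. By (c), we can take for $\mathcal D$ a small disc in $\cW$, of dimension $I(h)+2=d(h)$. By (a) and (b), the flows off the unstable manifold converge at the exact rate $|\tau|^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:few}
If $\alpha>\frac13$ and $v\in\cA$ is of Type I, then $z(v'(\cdot,t))<4m$ for all $t\leq0$.
\end{lemma}

\begin{proof}
Otherwise $z(\bar v')\geq4m$ for all $\tau\ll0$. Let $h$ be the limit of $\bar v$. If $h\not\equiv1$, then $h'$ has $2k$ zeros, all simple, and $k<2m$. This is a contradiction.

Let $h\equiv1$. For $\tau\ll0$ all rotations of $\bar v(\cdot,\tau)$ lie in $\cW$, so $\bar v'$ is tangent to $\cW$ at $\bar v$. Hence $\bar v'/\|\bar v'\|_X$ converges in $X$, along a sequence, to some $y\in Y\setminus\{0\}$. By Rolle's theorem, $y$ has at least $4m$ zeros counted with multiplicity. But $y$ is a trigonometric polynomial in $\theta/m$ of degree at most $m\omega<2m$.
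\end{proof}

\section{Classification of Type II flows}\label{sec:classII}

In this section $\frac13<\alpha\leq1$. We give $\cA$ the metric $\|v(\cdot,0)-\tilde v(\cdot,0)\|_{L^\infty}$ and set
\[
\cO=\{v\in\cA:\ z(v'(\cdot,0))\geq4m\}.
\]
The condition says that $v(\cdot,0)$ alternately rises and falls along some $4m$ cyclically ordered points. So $\cO$ is open in $\cA$.

By Lemma \ref{lem:few}, every $v\in\cO$ is of Type II. By Theorems \ref{thm:sturm} and \ref{thm:zero}, $v'$ has exactly $4m$ zeros at all $t<0$ outside a discrete set. The solution extends slightly beyond $t=0$, where $v'$ still has at least $4m$ zeros. So this number never drops, and $v(\cdot,t)$ has exactly $4m$ critical points, all non-degenerate, for every $t\leq0$. By Theorem \ref{thm:zero}, every Type II solution lies in $\cO$ after a time translation. With Lemma \ref{lem:few}, this proves Theorem \ref{thm:II}(i).

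\subsection{Compactness and existence}
Let $\cP$ be the space of real trigonometric polynomials in $\theta/m$ of degree at most $2m$. It has dimension $4m+1$, and a non-zero element has at most $4m$ zeros counted with multiplicity.

\begin{lemma}[compactness]\label{lem:compact}
\leavevmode
\begin{enumerate}[\rm(a)]
\item Let $v_i$ solve \eqref{eq:v} on $[-T_i,0]$, with $T_i\to\infty$ and $|\log v_i(\cdot,0)|\leq K$. Then a subsequence converges smoothly on compact subsets of $\T\times(-\infty,0]$ to an element of $\cA$.
\item Fix $T,K>0$ and $g\in C^\infty(\T)$. For $p\in\cP$ with $g+p>0$, let $v^p$ be the solution with $v^p(\cdot,-T)=g+p$. The set of such $p$ for which $v^p$ exists on $[-T,0]$ and $|\log v^p(\cdot,0)|\leq K$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:harnack}, a solution on $[-T,0]$ satisfies
\begin{equation}\label{eq:upper}
v(\cdot,t)\leq\Big(\frac{T}{t+T}\Big)^{\frac1{1+q}}v(\cdot,0).
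\end{equation}

(a) On a fixed time interval $[-S,0]$ and for large $i$, \eqref{eq:upper} and \eqref{eq:length} give $v_i\leq C$ and $\int v_i^{-q}\leq C$. By \eqref{eq:harnack}, $v_i''\geq-C-Cv_i^{-q}$. Since $\int v_i''=0$, we get $|v_i'|\leq\int|v_i''|\leq C$. Hence $\int_0^1(\min v_i+Cs)^{-q}ds\leq C$. As $q\geq1$, this bounds $v_i$ from below, and parabolic estimates finish the proof.

(b) The right side of \eqref{eq:upper} is integrable in time. So for $p$ in the set, \eqref{eq:length} gives
\begin{equation}\label{eq:initial}
\int(g+p)^{-q}\leq C,\qquad\int_a^{a+\pi}(g+p)^{-q}\sin(\theta-a)\,d\theta\geq2e^{-qK}\quad\text{for all }a .
\end{equation}
Suppose that $\|p_i\|\to\infty$ and $p_i/\|p_i\|\to p_*$. Then $p_*\geq0$, so $p_*$ has at most $2m$ distinct zeros. As $\T$ has length $2\pi m$, we have $p_*>0$ on some interval $(a,a+\pi)$. There $(g+p_i)^{-q}\to0$ locally uniformly. The total mass is bounded and the sine vanishes at the endpoints, so the second integral in \eqref{eq:initial} tends to $0$. This contradiction shows that the set is bounded.

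If $p_i\to p$, then $\int(g+p)^{-q}\leq C$ by Fatou's lemma, and $q\geq1$ forces $g+p>0$. By continuous dependence and \eqref{eq:upper}, $v^p$ cannot blow up in $(-T,0]$. So $p$ belongs to the set.
\end{proof}

In particular, convergence in $\cA$ implies smooth convergence on compact sets.

\begin{lemma}[symmetric solution]\label{lem:sym}
There is $v_*\in\cO$ with $v_*(\theta,0)=\Phi(\cos2\theta)$, where $\Phi:[-1,1]\to[1,2]$ is an increasing homeomorphism.
\end{lemma}

\begin{proof}
Fix $T>0$. For $b>0$ and $s\in[0,1)$, let $v^{b,s}$ start from $b(1+s\cos2\theta)\in\cP$ at time $-T$. Consider the $b$ for which $v^{b,s}$ exists on $[-T,0]$ with $\max v^{b,s}(\cdot,0)<2$. By the comparison principle they form a bounded interval $(0,b(s))$. By \eqref{eq:upper}, the solution with $b=b(s)$ exists on $[-T,0]$, and its maximum at $t=0$ is $2$. This maximum is strictly increasing in $b$, so $b(s)$ is continuous.

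The minimum of $v^{b(s),s}(\cdot,0)$ equals $2$ at $s=0$. If it were at least $1$ for all $s$, Lemma \ref{lem:compact}(b) would confine the initial data to a compact set of positive functions. This fails as $s\to1$. So the minimum equals $1$ for some $s$.

Let $T\to\infty$. By Lemma \ref{lem:compact}(a) we obtain an even $\pi$-periodic $v_*\in\cA$ with maximum $2$ and minimum $1$ at $t=0$. Thus $v_*\in\cO$, and by symmetry its $4m$ critical points are the multiples of $\frac\pi2$. We rotate by $\frac\pi2$ if necessary.
\end{proof}

\subsection{The manifold of solutions}
Let $\Pi(v)$ be the $L^2$-projection of $v(\cdot,0)^{-q}$ to $\cP$. By the Sturm--Hurwitz theorem, a non-zero continuous function orthogonal to $\cP$ changes sign at least $4m+2$ times. Hence, for any two solutions,
\begin{equation}\label{eq:SH}
\Pi(v)=\Pi(\tilde v)\ \text{ and }\ z\big(v(\cdot,0)-\tilde v(\cdot,0)\big)\leq4m\quad\Longrightarrow\quad v=\tilde v .
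\end{equation}

\begin{proposition}\label{prop:chart}
$\Pi$ maps $\cO$ homeomorphically onto an open subset of $\cP$.
\end{proposition}

\begin{proof}
The map is continuous, and it is injective by Theorem \ref{thm:zero} and \eqref{eq:SH}. We show that it is open. Let $v\in\cO$. Take $\varepsilon<\min v(\cdot,0)$ so small that the closed $\varepsilon$-ball $\mathcal B\subset\cA$ about $v$ lies in $\cO$.

For $T>0$ we apply Lemma \ref{lem:compact}(b) with $g=v(\cdot,-T)$. Let $K_T$ be the set of $p$ for which $v^p$ exists on $[-T,0]$ and
\[
\|v^p(\cdot,0)-v(\cdot,0)\|_{L^\infty}\leq\varepsilon .
\]
It is compact and contains $0$. By continuous dependence, equality holds on $\partial K_T$. Two of the initial data differ by an element of $\cP$. So $\Pi_T(p):=\Pi(v^p)$ is injective on $K_T$, by Theorem \ref{thm:sturm} and \eqref{eq:SH}.

There is $\delta>0$ such that $\|\Pi_T(p)-\Pi(v)\|\geq\delta$ on $\partial K_T$ for all large $T$. Indeed, otherwise Lemma \ref{lem:compact}(a) would give $\tilde v\in\mathcal B$ at distance $\varepsilon$ from $v$ with $\Pi(\tilde v)=\Pi(v)$, contrary to injectivity on $\cO$.

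Let $B_\delta\subset\cP$ be the open $\delta$-ball about $\Pi(v)$. The set $\Pi_T(K_T)\cap B_\delta$ is non-empty and closed in $B_\delta$, and it is open by invariance of domain. So $B_\delta\subset\Pi_T(K_T)$ for all large $T$. Letting $T\to\infty$ and using Lemma \ref{lem:compact}(a), we obtain $B_\delta\subset\Pi(\mathcal B)$.
\end{proof}

The closing condition \eqref{eq:closing} says that the coefficients of $\cos\theta$ and $\sin\theta$ in $\Pi(v)$ vanish, and $v_*$ satisfies it. So the closed solutions in $\cO$ correspond to a non-empty open subset of a vector space of dimension $4m-1$. Thus Theorem \ref{thm:II}(iii) will follow from (ii).

\subsection{Classification}
Let $\widehat\cO$ be the set of pairs $(v,\vartheta)\in\cO\times\R$ such that $\vartheta$ is a local maximum point of $v(\cdot,0)$. The critical points are non-degenerate, so the projection $\widehat\cO\to\cO$ is a local homeomorphism. By Proposition \ref{prop:chart}, $\widehat\cO$ is a manifold of dimension $4m+1$. Let $\vartheta=\theta_1<\theta_2<\cdots$ be the consecutive critical points, and define the continuous map
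\[
V:\widehat\cO\to\R\times\cC,\qquad V(v,\vartheta)=\big(\vartheta,v(\theta_1,0),\dots,v(\theta_{4m},0)\big).
\]

\begin{lemma}\label{lem:inj}
$V$ is locally injective, and $(v_*,0)$ is the only preimage of the point $(0,2,1,\dots,2,1)$.
\end{lemma}

\begin{proof}
Suppose that $V(v_1,\vartheta)=V(v_2,\vartheta)$ and $v_1\neq v_2$. Put $g_j=v_j(\cdot,0)$. Matching the monotone arcs of $g_1$ and $g_2$, we obtain an increasing homeomorphism $\chi$ of $\R$ with
\[
g_2=g_1\circ\chi,\qquad\chi(\vartheta)=\vartheta,\qquad\chi(\theta+2\pi m)=\chi(\theta)+2\pi m .
\]
The periodic function $\chi(\theta)-\theta$ is not constant. Choose $\varphi$ strictly between its minimum and its maximum, such that
\[
b(\theta):=\chi(\theta)-\theta-\varphi
\]
is not in $\pi\Z$ at any critical point of $g_2$. Both $b$ and $\sin b$ change sign at least twice on $\T$. Let $w=g_1(\cdot+\varphi)-g_2$. In each of the two situations of the lemma we show that $z(w)\geq4m+2$, which contradicts Theorem \ref{thm:zero}.

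First let $v_1=v_*$ and $\vartheta=0$. Then $w$ has the sign of
\[
\cos2(\theta+\varphi)-\cos2\chi=2\sin(\chi+\theta+\varphi)\sin b .
\]
The first factor has exactly $4m$ zeros on $\T$, and it changes sign at each of them. At a common zero of the two factors we would have $2\chi\in\pi\Z$, so $\theta$ would be a critical point of $g_2$. The choice of $\varphi$ excludes this. Hence $z(w)\geq4m+2$.

Next let $(v_1,\vartheta)$ and $(v_2,\vartheta)$ lie in a small neighborhood of a given point of $\widehat\cO$. Then $\chi$ is uniformly close to the identity and $\varphi$ is small. We replace $g_1$ by $g_1(\cdot+\varphi)$ and $\chi$ by $\chi-\varphi$, so that $w=g_1-g_1\circ\chi$ and $b=\chi-\mathrm{id}$.

Let $\theta_j$ be the critical points of $g_2$, and let $I_j$ be the closed interval with endpoints $\theta_j$ and $\chi(\theta_j)$. These intervals are disjoint. Since $\chi$ is increasing and $b(\theta_j)\neq0$, the function $b$ has no zero on $I_j$. If $\theta$ lies in the gap between $I_j$ and $I_{j+1}$, then $\theta$ and $\chi(\theta)$ both lie in $(\chi(\theta_j),\chi(\theta_{j+1}))$, where $g_1'$ has the sign $(-1)^j$. So $w$ has the sign of $(-1)^{j+1}b$ in this gap. Therefore $w$ changes sign across each of the $4m$ intervals $I_j$, and also wherever $b$ changes sign in the gaps. Again $z(w)\geq4m+2$.
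\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:II}}]
Only (ii) remains, and it suffices to show that $V$ is a homeomorphism. By Lemma \ref{lem:inj} and invariance of domain, $V$ is a local homeomorphism.

It is also proper. Indeed, let $V(v_i,\vartheta_i)\to(\vartheta,c)\in\R\times\cC$. By Lemma \ref{lem:compact}(a), a subsequence of $v_i$ converges to some $v\in\cA$. We may assume that the critical points converge to $\vartheta=\theta_1\leq\dots\leq\theta_{4m}\leq\vartheta+2\pi m$. Then $v(\theta_j,0)=c_j$, and $v(\cdot,0)$ is monotone between consecutive points. The inequalities defining $\cC$ are strict, so the $\theta_j$ are distinct local extrema. Hence $(v,\vartheta)\in\widehat\cO$.

A proper local homeomorphism to the connected manifold $\R\times\cC$ is a covering map. By Lemma \ref{lem:inj}, one of its fibers is a single point. So $V$ is a homeomorphism.
\end{proof}

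\appendix
\section{Morse index of immersed shrinkers}

The non-constant positive periodic solutions of $h''+f(h)=0$ on $\R$ are determined up to translation by their maximum $h_+$. As $h_+$ increases, the minimum $h_-$ decreases from $1$ to $0$. Let $\Theta$ be the half-period. By \cite[Theorem 3.1]{A03}, $\Theta\to\pi/\omega$ as $h_-\to1$, and $\Theta\to\pi/\min\{2,1+q\}$ as $h_-\to0$. A shrinker with $k$ maxima on $\T$ corresponds to $\Theta=\pi m/k$.

The monotonicity of $\Theta$ and the substitution below are due to Andrews \cite{A03}. We include a proof because we need the strict sign of the derivative.

\begin{lemma}\label{lem:period}
The derivative $d\Theta/dh_+$ has the sign of $q-3$.
\end{lemma}

\begin{proof}
Let $\beta=\frac{q+3}3$ and $w=h^\beta$. Since $\frac12h'^2+W(h)$ is constant,
\[
w'^2=S(w):=-\beta^2w^2+C_1w^{a_1}+C_2w^{a_2},\qquad a_1=\tfrac{2q}{q+3},\quad a_2=\tfrac{3-q}{q+3},
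\]
where $w^{a_2}$ is replaced by $w^{1/2}\log w$ if $q=1$. Put $\mu=a_1a_2$. As $a_1+a_2=1$, we have $S_{ww}+\mu w^{-2}S=-\beta^2(2+\mu)$.

Let $w_\pm=h_\pm^\beta$ and $\sigma=w_-/(w_+-w_-)$, so that $d\sigma/dh_+<0$. Substitute $w=(w_+-w_-)(\sigma+x)$ and $R(x)=S/(w_+-w_-)^2$. Then
\[
R_{xx}+\frac{\mu R}{(\sigma+x)^2}=-\beta^2(2+\mu),\qquad R(0)=R(1)=0,\qquad\Theta=\int_0^1R^{-1/2}dx .
\]
The operator on the left annihilates the positive function $(\sigma+x)^{a_1}$, so it obeys the maximum principle. It maps $R_\sigma$ to $2\mu(\sigma+x)^{-3}R$, and $R_\sigma$ vanishes at both ends. Hence $R_\sigma$ has the sign of $-\mu$ in $(0,1)$. The zeros of $R$ are simple, so we may differentiate under the integral. We find that $d\Theta/d\sigma$ has the sign of $\mu$, which is that of $3-q$.
\end{proof}

For $m=1$ the next result is in \cite{CS0}; for $\alpha=1$ compare \cite{EW}.

\begin{proposition}\label{prop:index}
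If $h\equiv1$, then $I(h)=2\lceil m\omega\rceil-1$. In this case $\ker\cL$ is spanned by $\cos\omega\theta$ and $\sin\omega\theta$ if $m\omega\in\Z$, and is trivial otherwise.

If $h\not\equiv1$ has $k$ maxima, then $I(h)=2k-1$ for $\alpha\leq\frac13$ and $I(h)=2k$ for $\alpha>\frac13$. Moreover $\ker\cL=\R h'$ if $\alpha\neq\frac13$.
\end{proposition}

\begin{proof}
For $h\equiv1$ we have $\cL=\alpha(\partial_\theta^2+\omega^2)$, and the claim follows from Fourier series.

In general, $I(h)$ is the number of negative eigenvalues of the Hill operator $J=-\partial_\theta^2-1-qh^{-1-q}$ on $\T$, and $\ker\cL=\ker J$. The eigenvalues of $J$ satisfy $\lambda_0<\lambda_1\leq\lambda_2<\lambda_3\leq\cdots$, and the eigenfunctions with exactly $2j$ zeros are those of $\lambda_{2j-1}$ and $\lambda_{2j}$.

Let $h(0)=h_+$ and $\eta=\partial h/\partial h_+$. Then $J\eta=0$, $\eta(0)=1$, $\eta'(0)=0$, and
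\[
\eta(\Theta)=\frac{dh_-}{dh_+}<0,\qquad\eta'(\Theta)=-h''(\Theta)\frac{d\Theta}{dh_+},\qquad h''(\Theta)>0 .
\]
Since $Jh'=0$, the Sturm separation theorem shows that $\eta$ has exactly one zero in $(0,\Theta)$. By Lemma \ref{lem:period}, $\eta'(\Theta)/\eta(\Theta)$ has the sign of $q-3$. The Pr\"ufer angle increases with the spectral parameter, so the second Neumann eigenvalue $\nu$ of $J$ on $[0,\Theta]$ has this sign as well.

The corresponding eigenfunction extends by reflection to an even eigenfunction on $\T$ with $2k$ zeros. The odd eigenfunction $h'$ also has $2k$ zeros. Hence the pair $\lambda_{2k-1},\lambda_{2k}$ consists of $0$ and $\nu$, and the assertions follow.
\end{proof}

\end{document}
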